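\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{conv}{Convention}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
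\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fX}{\mathfrak X}
\newcommand{\bA}{\mathbf A}
\newcommand{\bN}{\mathbf N}
\newcommand{\bD}{\mathbf D}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\ord}{ord}

\title{\textsc{Projectivity of relative Wach modules\\ over a projective base}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
The Wach module, or the prismatic $F$-crystal, of a relative crystalline lattice need not be projective.
We show that over a smooth projective base the failure is controlled by the degree of the Hodge filtration.
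On a curve of genus $g\geq1$ we give an exact formula for the number of bad points, counted with multiplicity.
For a lattice of rank $n$ this number is at most $(g-1)(n^3-n)/(6(p-1))$.
In any dimension, there are no bad points once $p>1+(g-1)(n^3-n)/6$, where $g$ is the sectional genus.
No assumption is made on the Hodge--Tate weights or on the ramification of the base field.
For large $p$ we deduce that crystalline and finite $q$-height local systems coincide over an unramified projective base, and that abelian schemes satisfy purity over an arbitrarily ramified one.
An example on a Shimura curve shows that a lower bound on $p$ is necessary.

\tableofcontents

\section{Introduction}

Integral $p$-adic Hodge theory describes lattices in crystalline representations by modules with a Frobenius.
Over a $p$-adic field these modules are free.
In families they may have singularities, and such singularities are the reason why abelian schemes can fail to extend across a closed point of a smooth arithmetic surface.
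The known ways to exclude them are local, and require small weights and small ramification.
This article gives a global criterion which requires neither.

\subsection{The arithmetic case}

Let $F$ be a finite unramified extension of $\QQ_p$.
Work of Wach and Berger \cite{Wac,Ber} attaches to each lattice $T$ in a crystalline representation of $G_F$ a free module $\bN(T)$ over $O_F[[\pi]]$, its Wach module.
For a totally ramified extension $K/F$, Kisin \cite{Kis} attaches to a crystalline lattice a free module over $O_F[[u]]$.
Bhatt and Scholze \cite{BS23} explain both constructions: crystalline lattices are equivalent to $F$-crystals in vector bundles on the prismatic site of $O_K$.
Freeness is automatic here, since a reflexive module over a regular local ring of dimension two is free.

\subsection{The relative case}

\subsubsection{Wach modules and prismatic $F$-crystals}

Let $R$ be $p$-completely \'etale over a formal torus over $O_F$.
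In \cite{Abh1}, Abhinandan introduces the representations of $\pi_1(R[1/p])$ of \emph{finite $q$-height}, which have by definition a projective Wach module.
He proves that they are crystalline, asks about the converse, and obtains it for representations coming from free Fontaine--Laffaille modules of level $[0,p-2]$.

The converse was later proved after enlarging the class of modules.
For a smooth formal scheme $\fX$ over $O_K$, Du--Liu--Moon--Shimizu \cite{DLMS} and Guo--Reinecke \cite{GR} attach to each crystalline $\ZZ_p$-local system $\LL$ a prismatic $F$-crystal $\cE(\LL)$.
For $K=F$, Abhinandan \cite{Abh2,Abh3} attaches to it Wach modules, which are values of $\cE(\LL)$.
These objects are only reflexive.
They fail to be locally free along a nowhere dense closed subset
\[
Z(\LL)\subset\fX_k
\]
of the special fibre.
This subset can be nonempty, as shown in \cite{DLMS} using the counterexamples to purity of Raynaud--Ogus--Gabber and Vasiu--Zink \cite{dJO,VZ}.
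It is known to be empty when the ramification index and the length of the interval of weights are both small with respect to $p$; see \cite{VZ,LM,DLMS} and, for semistable bases, \cite[Proposition 3.5]{SB}.

\subsubsection{Main result}

Now let $X\subset\PP^N_{O_K}$ be smooth and projective over $O_K$, with geometrically connected fibres of dimension $d\geq1$.
Let $H$ be the hyperplane class and $g$ the genus of a smooth curve section of $X_{\overline K}$ (so $g$ is the genus of $X_K$ if $d=1$).
Put $g_+=\max(g-1,0)$.
A crystalline $\ZZ_p$-local system $\LL$ on $X_K$ has an associated filtered vector bundle with connection $D$, and we define its \emph{Hodge degree} by
\[
\deg\LL=\sum_{j\in\ZZ}j\,c_1(\gr^jD)\cdot H^{d-1}.
\]

\begin{thm}[see Theorem \ref{thm:main} and Corollary \ref{cor:wach}]\label{thm:intro}
Let $\LL$ be a crystalline $\ZZ_p$-local system of rank $n$ on $X_K$.
If $\deg\LL<p-1$, then $\cE(\LL)$ is a crystal in vector bundles.
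This holds for every $\LL$ of rank $n$ as soon as
\begin{equation}\label{eq:bound}
p>1+\frac{n^3-n}{6}\,g_+ .
\end{equation}
In particular, if $K=F$ and \eqref{eq:bound} holds, then a $\ZZ_p$-local system of rank $n$ on $X_F$ is crystalline if and only if it has finite $q$-height locally on the formal completion of $X$.
\end{thm}

The bound \eqref{eq:bound} involves neither the weights nor $K$, and the conclusion holds for all lattices in $\LL[1/p]$.
For a curve, Theorem \ref{thm:intro} comes from an identity which holds for every $p$.
To state it, take the residue field $k$ to be algebraically closed.
The restriction of $\cE(\LL)$ to $X_k$ is torsion free, and its reflexive hull $\cM$ is an $F$-crystal in vector bundles.
Let $\ell_x$ be the colength of the former in the latter at $x\in X_k$.
It is positive exactly when $x\in Z(\LL)$.
Let $\delta(\cM)$ be the degree of the cokernel of Frobenius on $\cM$ (see \S\ref{subsec:nef}).

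\begin{thm}[see Theorem \ref{thm:main}]\label{thm:intro-mass}
If $d=1$, then $\delta(\cM)\geq0$ and
\[
(p-1)\sum_{x\in Z(\LL)}\ell_x=\deg\LL-\delta(\cM)\leq\frac{n^3-n}{6}\,g_+ .
\]
\end{thm}

The proof has three steps.
First, the determinant of the cokernel of Frobenius on $\cE(\LL)$ is a line bundle $\lambda$ on $X$.
On the generic fibre it is the Griffiths bundle of $D$, whose degree is bounded because $D$ has a connection.
Second, we restrict to a curve in the special fibre and replace the crystal by a vector bundle.
This introduces a local defect at each bad point.
Pullback by Frobenius multiplies the defect by $p$, so the degree of $\lambda$ drops by $p-1$ times the total defect.
By iterating Frobenius we show that the remaining degree is nonnegative.
Third, we prove that the defect is positive at every point of $Z(\LL)$, including the components of high codimension.
This step uses the ampleness of the determinant bundle on the Witt vector affine Grassmannian, a theorem of Bhatt and Scholze \cite{BS17}.

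\begin{rem}
The factor $p-1$ is suggested by Moret-Bailly's pencil of supersingular abelian surfaces \cite{MB}.
Its Hodge bundle has degree $p-1$, and it underlies the example of Raynaud--Ogus--Gabber.
\end{rem}

\begin{rem}
Some lower bound on $p$ is needed.
In \S\ref{sec:example} we construct, on a projective Shimura curve over $O_F$, a crystalline lattice of rank $p^2+3$ whose Wach module is not projective at any supersingular point.
We do not know the best possible bound in Theorem \ref{thm:intro}, and we do not treat bases with bad reduction or with a boundary.
\end{rem}

\subsection{$p$-divisible groups and abelian schemes}

Both assertions below can fail for affine $X$ when the ramification index is at least $p$ (see \cite{VZ}).

\begin{thm}[see Corollaries \ref{cor:bt} and \ref{cor:ab}]
Let $X$ be as above, with $K$ arbitrarily ramified.
\begin{enumerate}
\item If $p>1+n^2g_+/4$, then every crystalline $\ZZ_p$-local system of rank $n$ on $X_K$ with Hodge--Tate weights in $\{0,1\}$ is the Tate module of a $p$-divisible group over $X$.
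\item If $p>1+ag_+$, then every abelian scheme of relative dimension $a$ over $X_K$ with good reduction at the generic point of $X_k$ extends to an abelian scheme over $X$.
\end{enumerate}
\end{thm}

\subsection{Setup and notations}

Let $p$ be any prime, $k$ a perfect field of characteristic $p$, $W=W(k)$ and $F=W[1/p]$.
Let $K/F$ be finite and totally ramified, and let $E(u)$ be the Eisenstein polynomial of a uniformizer.
Put $\fS=W[[u]]$ with $\varphi(u)=u^p$.
The cyclotomic character has Hodge--Tate weight $1$.

In \S\S\ref{sec:crystals}--\ref{sec:defect}, $\fX$ is a connected, quasi-compact, separated and smooth formal scheme of relative dimension $d$ over $O_K$, and $\LL$ is a crystalline $\ZZ_p$-local system of rank $n$ on its generic fibre.
From \S\ref{sec:global} on, $\fX$ is the completion of $X$.

\begin{conv}
Our constructions commute with the flat base change $W\to W(\overline k)$.
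When proving statements about $Z(\LL)$ we therefore take $k$ algebraically closed.
\end{conv}

\section{Crystalline local systems and prismatic $F$-crystals}\label{sec:crystals}

This section collects what we need about $\cE(\LL)$, and constructs the line bundle $\lambda$.

\subsection{Charts and coherent crystals}

A \emph{chart} is a connected affine open $\Spf R\subset\fX$ with an \'etale map to $\Spf O_K\langle t_1^{\pm1},\dots,t_d^{\pm1}\rangle$.
Then $R=R_0\otimes_WO_K$ for a unique $p$-completely \'etale $W\langle t_1^{\pm1},\dots,t_d^{\pm1}\rangle$-algebra $R_0$.
Put $A=R_0[[u]]$, with $\varphi(t_i)=t_i^p$.
The ring $A$ is regular, $\varphi$ is flat on it, and $(A,(E))$ is an object of the prismatic site of $\fX$ over $\fS$, with $A/E=R$.

These prisms cover the final object.
A finite coproduct of charts on the same open set is faithfully flat over each of them.
This follows from \cite[Proposition 3.13]{BS22}, since $A$ is noetherian.

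A crystal in perfect complexes on this site will be called \emph{coherent} if its values on charts lie in degree $0$.
By flat descent and the regularity of $A$, a coherent crystal amounts to finitely generated modules on the charts together with descent data.
Thus coherent crystals form an abelian category, stable under $\varphi^*$.
Their values on arbitrary prisms lie in cohomological degrees $\leq0$.
A coherent sheaf $\cG$ on $\fX$ gives the coherent crystal
\[
\cG\otimes\overline\cO:\ B\longmapsto\cG\otimes^L_{\cO_\fX}B/E.
\]

\subsection{The crystal of a lattice}

An \emph{analytic $F$-crystal} assigns to each prism $(B,I)$ over $\fX$ a vector bundle on $\Spec B\setminus V(p,I)$, compatibly with base change, together with a Frobenius which is an isomorphism away from $V(I)$.

\begin{thm}[\cite{DLMS}, {\cite[Theorem A]{GR}}]
The \'etale realization is a tensor equivalence from analytic $F$-crystals on the absolute prismatic site of $\fX$ to crystalline $\ZZ_p$-local systems on the generic fibre.
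\end{thm}

On a chart, let $\fM$ be the module of sections over $\Spec A\setminus V(p,u)$ of the analytic $F$-crystal of $\LL$.
It is a finitely generated reflexive $A$-module.
Taking sections commutes with flat base change, so these modules define a coherent crystal $\cE=\cE(\LL)$ (compare \cite[\S5]{GR}).
A Tate twist of $\LL$ changes $\cE$ by an invertible crystal.
After such a twist we may and do assume that, for some $h\geq0$,
\[
E^h\cE\subset\varphi^*\cE\subset\cE .
\]

We also use the compatibility with the de Rham realization.
Let $(D,\nabla,\Fil^\bullet)$ be the filtered bundle of $\LL$.
There is an isomorphism
\begin{equation}\label{eq:dR}
(\varphi^*\cE/E)(B)[1/p]\simeq D\otimes_{\cO_\fX}B/E,
\end{equation}
natural in prisms $B$ with $B/E$ flat over $\fX$.
On a chart it carries the image of $\varphi^*\fM\cap E^j\fM$, with $p$ inverted, onto $\Fil^jD$.
For the isomorphism see \cite[\S3.6]{BL} and \cite[\S4]{GR}.
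The assertion on filtrations is \cite[Proposition 7.9]{Sch}, because on perfect prisms the completions of $\cE[1/p]$ and $\varphi^*\cE[1/p]$ along $E$ are the two $\mathbb B^+_{\mathrm{dR}}$-lattices considered there.

\begin{defi}
The \emph{singular locus} $Z=Z(\LL)\subset\fX_k$ is given on a chart by the set of primes of $A$ at which $\fM$ is not free.
This is a closed subset of $V(p,u)=\Spec R_0/p$.
\end{defi}

By flat descent $Z$ does not depend on the charts, and it is empty if and only if $\cE$ is a crystal in vector bundles.
It misses the generic point of $\fX_k$, since $A_{(p,u)}$ is regular of dimension two.
On a chart we put
\[
M=\fM/u\fM .
\]
As $\fM$ is reflexive, $M$ is a torsion free $R_0$-module.
Its non-free locus in $\Spec R_0$ is again $Z$; in particular $M[1/p]$ is projective.
For a point $\eta$ of codimension one in $\fX_k$, the ring $R_{0,\eta}$ is regular of dimension two, so $M_\eta^{\vee\vee}$ is free.
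We set
\[
\ell_\eta=\length\big(M_\eta^{\vee\vee}/M_\eta\big).
\]
This integer is positive if and only if $\eta\in Z$.
Its independence of the chart will follow from Lemma \ref{lem:length}.

\subsection{Wach modules}\label{subsec:wach}

Suppose that $K=F$, and let $T$ be the representation of $\pi_1(R[1/p])$ given by $\LL$ on a chart.
Let $\bA_R^+\simeq R[[\pi]]$ and $q=\varphi(\pi)/\pi$ be as in \cite{Abh1}.
By \cite{Abh2}, $T$ has a Wach module $\bN(T)$.
This is a finitely generated $\bA_R^+$-submodule of the \'etale $(\varphi,\Gamma_R)$-module $\bD(T)$, which generates it and is stable under $\varphi$ and $\Gamma_R$.
The group $\Gamma_R$ acts trivially on $\bN(T)/\pi$, and $\bN(T)/\varphi^*\bN(T)$ is killed by a power of $q$.
By \cite{Abh3}, $\bN(T)$ is the module of sections of the analytic $F$-crystal of $T$ on the prism $(\bA_R^+,(q))$, which is a flat cover of the final object.
Hence $\bN(T)$ is projective if and only if $Z$ does not meet the chart.

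\subsection{The Griffiths line bundle}

Let $\cF=\cE/\varphi^*\cE$.

\begin{prop}\label{prop:filtration}
There are coherent sheaves $\cG^1,\dots,\cG^h$ on $\fX$ with $\cG^j[1/p]=\Fil^jD$, and a finite filtration of $\cF$ by coherent crystals whose graded pieces are the $\cG^j\otimes\overline\cO$.
\end{prop}
\begin{proof}
Put $\cN^j=\varphi^*\cE\cap E^j\cE$.
The crystals $E^{-j}\cN^j$ increase from $\varphi^*\cE$ for $j=0$ to $\cE$ for $j=h$.
The $j$-th successive quotient is isomorphic to $\cN^j/E\cN^{j-1}$.
Since $\cN^j\cap E\varphi^*\cE=E\cN^{j-1}$, this is the image of $\cN^j$ in $\varphi^*\cE/E$.

On a chart, $\varphi^*\fM$ is reflexive, so $\varphi^*\fM/E$ has no $p$-torsion.
By \eqref{eq:dR}, the image of $\cN^j$ is thus a finitely generated $R$-submodule $G^j$ of the sections of $D$, with $G^j[1/p]=\Fil^jD$.
Take two charts on the same open set, with coproduct $B$.
By the naturality of \eqref{eq:dR}, the two submodules $G^j$ agree after the faithfully flat extension $R\to B/E$, so they are equal.
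They therefore glue to a coherent sheaf $\cG^j$.
The same naturality identifies the descent data of $\cN^j/E\cN^{j-1}$ and of $\cG^j\otimes\overline\cO$.
\end{proof}

Since $\fX$ is regular, each $\cG^j$ has a determinant.
We define
\[
\lambda=\bigotimes_{j=1}^h\det\cG^j\in\operatorname{Pic}(\fX).
\]
Its generic fibre is the Griffiths bundle $\bigotimes_{j\geq1}\det\Fil^jD$.

\section{Lattices over perfect schemes}\label{sec:perfect}

The modules $M$ attached to different charts can be glued after passing to the perfection of $\fX_k$.
We now set up the tools needed to work there.

\subsection{Determinants and the Grassmannian}

Let $S$ be a quasi-compact separated perfect scheme.
Call a perfect complex on $W(S)$ \emph{torsion} if it becomes acyclic after inverting $p$.

\begin{thm}[{\cite[Theorems 5.7 and 8.3]{BS17}}]\label{thm:BS}\leavevmode
\begin{enumerate}
\item A torsion complex $\cQ$ on $W(S)$ has a determinant $\det\cQ$, which is a line bundle on $S$.
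It is functorial for isomorphisms, compatible with pullback in $S$, and multiplicative in exact triangles.
For a perfect complex of $\cO_S$-modules it is the usual determinant.
\item The functor $\Gr$ of locally free lattices in $W(\cO_S)^m$ of a given colength is the perfection of a projective scheme.
The determinant $\cL$ of the universal quotient is ample on $\Gr$.
\end{enumerate}
\end{thm}

Applying (i) to the Frobenius of $S$ gives $\det\varphi^*\cQ\simeq(\det\cQ)^{\otimes p}$.

\begin{lem}\label{lem:extend}
Let $S$ be integral with generic point $\xi$, and let $\cM$ be a vector bundle on $W(S)$.
\begin{enumerate}
\item A section of $\cM[1/p]$ which lies in $\cM_\xi$ is a section of $\cM$.
\item Let $S$ be the perfection of a smooth curve, or of the spectrum of a discrete valuation ring.
Then each lattice in $\cM_\xi[1/p]$ is the fibre at $\xi$ of a unique vector bundle $\cM'$ with $\cM'[1/p]=\cM[1/p]$.
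\end{enumerate}
\end{lem}
\begin{proof}
For a perfect domain $P$ we have $W(P)=W(P)[1/p]\cap W(\Frac P)$.
This gives (i), and the uniqueness in (ii).
For existence we may then work locally, trivialize $\cM$, and scale the lattice into $\cM_\xi$.
It now defines a point $\xi\to\Gr$, which extends to $S$ by Theorem \ref{thm:BS} (ii).
\end{proof}

For a perfect ring $P$ with a map $\Spec P\to\fX_k$, the prism $(W(P),(p))$ lies over $\fS$ via $u\mapsto0$.
So any perfect $S\to\fX_k$ carries a perfect complex $\cE_S$ on $W(S)$, in degrees $\leq0$.
It has a map $\varphi^*\cE_S\to\cE_S$ whose cone $\cF_S$ is torsion.
Over a chart we have
\[
\cE(W(P))=M\otimes^L_{R_0}W(P),
\]
where $R_0\to W(P)$ is the Frobenius-equivariant lift of $R_0\to P$.
By Proposition \ref{prop:filtration}, $\cF_S$ is a successive extension of the complexes $\cG^j\otimes^L\cO_S$.
Hence
\begin{equation}\label{eq:detF}
\det\cF_S\simeq\lambda|_S .
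\end{equation}

\subsection{$F$-crystals on complete curves}\label{subsec:nef}

Let $C$ be a smooth projective connected curve over $k$, and let $S=C^\perf$.
The degree on $\operatorname{Pic}(C)$ extends to a map $\operatorname{Pic}(S)=\operatorname{Pic}(C)[1/p]\to\ZZ[1/p]$.
Let $\cM$ be a vector bundle on $W(S)$ with a map $\varphi^*\cM\to\cM$ which is an isomorphism after inverting $p$.
Put
\[
\delta(\cM)=\deg\det(\cM/\varphi^*\cM).
\]
The next lemma is analogous to the nonnegativity of the Hodge degree of an abelian scheme.
Related statements for $G$-zips are proved in \cite{Gol}.

\begin{lem}\label{lem:nef}
We have $\delta(\cM)\geq0$.
\end{lem}
\begin{proof}
Let $c$ be the length of $\cM/\varphi^*\cM$ at the generic point $\xi$.
For $s\geq1$, let $\cM_s\subset\cM$ be the image of the $s$-th iterate of Frobenius.
Then $\cM/\cM_s$ has generic length $sc$, and
\[
\deg\det(\cM/\cM_s)=(1+p+\dots+p^{s-1})\,\delta(\cM).
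\]
We will bound the left side from below by a linear function of $s$.

Let $\cN_i$ be the vector bundle extending the lattice $\cM_{s,\xi}+p^i\cM_\xi$.
Then $\cN_0=\cM$, and $\cN_i=\cM_s$ for large $i$.
By Lemma \ref{lem:extend} (i), we have $p\cN_i\subset\cN_{i+1}\subset\cN_i$ and $p^i\cM\subset\cN_i$.
The quotient $\cN_i/\cN_{i+1}$ is killed by $p$ and has projective dimension at most one, so it is a vector bundle on $S$ by \cite[Lemma 7.8]{BS17}.
Let $r_i$ be its rank; then $\sum r_i=sc$.
Multiplication by $p^i$ gives a generically surjective map $\cM/p\to\cN_i/\cN_{i+1}$.

The bundle $\cM/p$ descends to a finite level of the perfection.
So there is a line bundle $\mathcal H$ on $S$, independent of $s$, such that $(\cM/p)\otimes\mathcal H$ is globally generated.
Then the determinant of $(\cN_i/\cN_{i+1})\otimes\mathcal H$ has a nonzero section, and $\deg(\cN_i/\cN_{i+1})\geq-r_i\deg\mathcal H$.
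Summing over $i$ gives
\[
(1+p+\dots+p^{s-1})\,\delta(\cM)\geq-sc\deg\mathcal H .
\]
Letting $s$ tend to infinity proves the lemma.
\end{proof}

\section{The defect along a branch}\label{sec:defect}

This section is local on $\fX$.
We attach a number to each branch of a curve in $\fX_k$, and show that it detects $Z$.

\subsection{Definition of the defect}\label{subsec:defdefect}

Call a chart \emph{small} if $M$ has a finite resolution by finite free $R_0$-modules.
Every point lies in a small chart.
On such a chart the projective module $M[1/p]$ is stably free.
So we can choose $r\geq0$ and an exact sequence
\begin{equation}\label{eq:presentation}
0\longrightarrow M\oplus R_0^r\longrightarrow R_0^m\longrightarrow Q\longrightarrow0,
\end{equation}
in which $Q$ is killed by a power of $p$.

Let $S\to\fX_k$ be as in Lemma \ref{lem:extend} (ii), with generic point $\xi$ mapping outside $Z$.
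Then $\cE_\xi$ is a lattice.
It extends to a unique vector bundle $\cM_S$ on $W(S)$ with $\cM_S[1/p]=\cE_S[1/p]$.
Indeed, over a small chart, \eqref{eq:presentation} and Lemma \ref{lem:extend} (ii) extend $\cE_\xi\oplus W(\xi)^r$.
The projector onto the first summand preserves this extension by Lemma \ref{lem:extend} (i), and its images glue by uniqueness.

By Lemma \ref{lem:extend} (i), the map $H^0(\cE_S)\to\cM_S[1/p]$ takes values in $\cM_S$, and Frobenius preserves $\cM_S$.
We obtain a Frobenius-equivariant exact triangle
\begin{equation}\label{eq:triangle}
\cE_S\longrightarrow\cM_S\longrightarrow\cQ_S ,
\end{equation}
in which $\cQ_S$ is torsion, and acyclic away from the preimage of $Z$.

Let $O$ be a discrete valuation ring of characteristic $p$, and let $v$ be the extension of its normalized valuation to $O^\perf$.
Let $\cQ$ be a torsion complex over $W(O^\perf)$ which is acyclic at the generic point.
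Then $\det\cQ$ is trivialized at the generic point, so it is a fractional ideal $a^{-1}O^\perf$.
Put $\ord\cQ=v(a)\in\ZZ[1/p]$.
This is additive in exact triangles, and $\ord(O^\perf/a)=v(a)$ for nonzero $a\in O^\perf$.

\begin{defi}
A \emph{branch} is a map $\gamma:\Spec O\to\fX_k$ which sends the generic point outside $Z$.
Its \emph{defect} is $e(\gamma)=\ord\cQ_S$, where $S=\Spec O^\perf$.
\end{defi}

\begin{lem}\label{lem:length}\leavevmode
\begin{enumerate}
\item Let $\Lambda$ be a regular local ring of dimension two with a Frobenius lift, such that $O=\Lambda/p$ is a discrete valuation ring.
If $N$ is a perfect $\Lambda$-complex with cohomology of finite length, then
\[
\ord\big(N\otimes^L_\Lambda W(O^\perf)\big)=\sum_i(-1)^i\length H^i(N).
\]
\item If $O$ is the local ring of $\fX_k$ at a point $\eta$ of codimension one, then $e(\gamma)=\ell_\eta$.
\item If $O$ is the local ring of a curve $Y\subset\fX_k$ at a smooth closed point $x$ of $Y$, then $e(\gamma)\in\ZZ$.
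\end{enumerate}
\end{lem}
\begin{proof}
For (i), additivity reduces us to the case where $N$ is the residue field.
If $t$ is a uniformizer of $O$, its base change is $O^\perf/t$, which has order $1$.

Suppose moreover that $\gamma$ is the reduction of a Frobenius-equivariant map $R_0\to\Lambda$.
The complex $M\otimes^L\Lambda$ is a vector bundle on the punctured spectrum of $\Lambda$, and $(M\otimes\Lambda)^{\vee\vee}$ is free.
By uniqueness, the base change of the latter to $W(O^\perf)$ is $\cM_S$.
So by (i), $e(\gamma)$ is the Euler characteristic of the cone of $M\otimes^L\Lambda\to(M\otimes\Lambda)^{\vee\vee}$.

For (ii), take $\Lambda=R_{0,\eta}$.
For (iii), choose a chart around $x$ in which $Y$ is defined by $t_2=\dots=t_d=1$.
The ideal $(t_2-1,\dots,t_d-1)$ of $R_0$ is stable under $\varphi$, and we take for $\Lambda$ the localization at $x$ of the quotient.
\end{proof}

\subsection{Positivity of the defect}

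\begin{prop}\label{prop:positive}
Every branch $\gamma$ satisfies
\[
e(\gamma)\geq\sum_\eta\ell_\eta\,v(\gamma^*z_\eta)\geq0,
\]
where $\eta$ runs over the points of $Z$ of codimension one in $\fX_k$, and $z_\eta$ is a local equation of the closure of $\eta$.
Moreover, $e(\gamma)>0$ if and only if $\gamma$ sends the closed point into $Z$.
\end{prop}

For the components of higher codimension we need a Lefschetz argument in the style of Grothendieck.

\begin{lem}\label{lem:lefschetz}
Let $x$ be a generic point of $Z$, of codimension at least two in $\fX_k$.
Then $M_x^{\vee\vee}$ is not free.
\end{lem}
\begin{proof}
Let $U$ be the punctured spectrum of $A_x$.
Then $\fM$ is locally free on $U$, and $\dim R_{0,x}\geq3$.
Suppose that $M_x^{\vee\vee}$ is free.
Then $H^0(U,M)=M_x^{\vee\vee}$ and $H^1(U,M)=0$.
So multiplication by $u$ is surjective on $H^1(U,\fM)$.
This module has finite length by local duality, hence it vanishes.
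It follows that $\fM_x=H^0(U,\fM)$ surjects onto $M_x^{\vee\vee}$.
Thus $M_x=M_x^{\vee\vee}$ is free, contrary to $x\in Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:positive}]
We work on a small chart, with a sequence \eqref{eq:presentation}.
Put $P=(R_0/p)^\perf$ and $V=\Spec P\setminus Z$.
The map $R_0/p\to P$ is faithfully flat, and so is $R_0/p^c\to W_c(P)$ for all $c$.
Hence $Q_P=Q\otimes^L_{R_0}W(P)$ lies in degree $0$.
After shrinking the chart, we fix a trivialization of $\det Q_P$.

Over $V$, the module $Q_P$ is the quotient of $W(\cO_V)^m$ by a locally free lattice.
It defines a map $\rho:V\to\Gr$, with $\rho^*\cL=\det Q_P|_V=\cO_V$.
By ampleness, there are $b\geq1$ and sections $s_0,\dots,s_l$ of $\cL^{\otimes b}$ whose nonvanishing loci are affine and cover $\Gr$.
Put $f_i=\rho^*s_i\in\cO(V)$.
These functions have no common zero on $V$.

\emph{Step 1: for each branch $\gamma$ in the chart,}
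\begin{equation}\label{eq:plucker}
b\,e(\gamma)=\min_iv(\gamma^*f_i).
\end{equation}
Let $S=\Spec O^\perf$.
The lattice $\cM_S\oplus W(O^\perf)^r\subset W(O^\perf)^m$ defines a map $\rho_S:S\to\Gr$, which agrees with $\rho\circ\gamma$ at the generic point.
From \eqref{eq:presentation} and \eqref{eq:triangle} we get an exact triangle
\[
\cQ_S\longrightarrow\gamma^*Q_P\longrightarrow W(O^\perf)^m/\big(\cM_S\oplus W(O^\perf)^r\big).
\]
It gives $\det\cQ_S\otimes\rho_S^*\cL\simeq\gamma^*\det Q_P=O^\perf$, compatibly with the trivializations at the generic point.
If $\det\cQ_S=a^{-1}O^\perf$, then $\rho_S^*\cL=aO^\perf$.
The sections $\rho_S^*s_i$ generate $\rho_S^*\cL^{\otimes b}=a^bO^\perf$, and this is \eqref{eq:plucker}.

\emph{Step 2: the inequality.}
By \eqref{eq:plucker} and Lemma \ref{lem:length} (ii), each $f_i$ has valuation at least $b\ell_\eta$ at each point $\eta$ of codimension one.
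Since $R_0/p$ is normal, the $f_i$ lie in $P$ and are locally divisible by $\prod z_\eta^{b\ell_\eta}$.
The inequality now follows from \eqref{eq:plucker}.

\emph{Step 3: all the $f_i$ vanish on $Z$.}
By \eqref{eq:plucker}, this will finish the proof.
Suppose that $f_0$, say, is nonzero at a point of $Z$.
We shrink the chart so that $f_0$ is a unit and $Z$ remains nonempty.
By Step 2, $Z$ now has codimension at least two, so $\cO(V)=P$.
The map $\rho$ takes values in the affine scheme $\{s_0\neq0\}$, and therefore extends to $\Spec P$.
Let $Q''$ be the corresponding quotient of $W(P)^m$.
It has projective dimension at most one.

By Lemma \ref{lem:extend} (i), $Q''$ embeds in its fibre at the generic point of $\Spec P$.
It also agrees with $Q_P$ over $V$.
So $Q''=Q_P/H^0_Z(Q_P)$.
By flatness this equals $Q'\otimes^L_{R_0}W(P)$, where $Q'=Q/H^0_Z(Q)$.
It follows that $\operatorname{Tor}_i^{R_0}(Q',\kappa)=0$ for $i\geq2$ and every residue field $\kappa$ of $P$.
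Hence the kernel of $R_0^m\to Q'$ is projective.
This kernel agrees with $M\oplus R_0^r$ outside $Z$, so it is $M^{\vee\vee}\oplus R_0^r$.
This contradicts Lemma \ref{lem:lefschetz}.
\end{proof}

As a first consequence, projectivity at a point can be tested on a single curve.

\begin{cor}
Let $\mathfrak Y\subset\fX$ be a connected closed formal subscheme which is smooth of relative dimension one over $O_K$.
If $\mathfrak Y_k\not\subset Z(\LL)$, then $Z(\LL|_{\mathfrak Y_K})=Z(\LL)\cap\mathfrak Y_k$.
\end{cor}
\begin{proof}
Let $A'$ be the prism of a chart of $\mathfrak Y$.
The complex $\cE(A')$ is a vector bundle outside finitely many closed points.
The reflexive hull of $H^0(\cE(A'))$ is the value on $A'$ of $\cE(\LL|_{\mathfrak Y_K})$.
So the cone $N$ of the map between these two values has cohomology of finite length, and $N\otimes^L_{A'}A'/u$ has Euler characteristic zero at each point.
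By Lemma \ref{lem:length} (i), the two crystals have the same defect at each closed point of $\mathfrak Y_k$.
Now apply Proposition \ref{prop:positive} to both.
\end{proof}

\section{Crystalline lattices over a projective base}\label{sec:global}

We return to the projective scheme $X$ of the introduction.
By formal and rigid GAGA, $\lambda$ and $(D,\nabla,\Fil^\bullet)$ are algebraic.
The class $c_1(D)$ is numerically trivial, since $D$ has a connection in characteristic zero.
Thus $\deg\LL$ is unchanged by Tate twists, and
\begin{equation}\label{eq:degree}
\deg\LL=\lambda|_{X_K}\cdot H^{d-1}=\lambda|_{X_k}\cdot H^{d-1}.
\end{equation}

\subsection{Statement of the main result}

\begin{thm}\label{thm:main}
Let $\LL$ be a crystalline $\ZZ_p$-local system of rank $n$ on $X_K$.
\begin{enumerate}
\item We have $\deg\LL\leq g_+(n^3-n)/6$.
\item If $d=1$, then $\deg\LL=\delta(\cM)+(p-1)\sum_x\ell_x$ and $\delta(\cM)\geq0$, where $\cM=\cM_S$ for $S=X_k^\perf$.
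\item In any dimension, $(p-1)\sum_\eta\ell_\eta\deg_H\overline{\{\eta\}}\leq\deg\LL$, the sum being over the points of codimension one in $X_k$.
\item If $\deg\LL<p-1$, then $\cE(\LL)$ is a crystal in vector bundles.
\end{enumerate}
\end{thm}

We compute the degree \eqref{eq:degree} on the special fibre, and then bound it on the generic fibre.

\subsection{The degree on the special fibre}

\begin{prop}\label{prop:formula}
Let $C$ be a smooth projective connected curve over $k$, and let $f:C\to X_k$ be a map whose image is not contained in $Z$.
For a closed point $y\in C$, let $e_y$ be the defect of the branch $\Spec\cO_{C,y}\to X_k$.
Then, with $S=C^\perf$,
\[
\deg f^*\lambda=\delta(\cM_S)+(p-1)\sum_ye_y\geq(p-1)\sum_ye_y\geq0 .
\]
\end{prop}
\begin{proof}
By the definition of the defect, $\det\cQ_S\simeq\cO_S(\sum e_y\,y)$.
The map $\varphi^*\cE_S\to\cM_S$ factors both through $\cE_S$ and through $\varphi^*\cM_S$.
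We compute the determinant of its cone from each factorization and obtain
\[
\det\cF_S\otimes\det\cQ_S\simeq\det(\varphi^*\cQ_S)\otimes\det(\cM_S/\varphi^*\cM_S).
\]
Taking degrees, and using \eqref{eq:detF} and $\det\varphi^*\cQ_S\simeq(\det\cQ_S)^{\otimes p}$, gives the equality.
The inequalities follow from Lemma \ref{lem:nef} and Proposition \ref{prop:positive}.
\end{proof}

\subsection{The degree on the generic fibre}

We use the standard bound on the instability of a bundle with connection, and include the argument.

\begin{lem}\label{lem:HN}
Let $D$ be a vector bundle of rank $n$ with a connection, on a smooth projective curve of genus $g$ over an algebraically closed field of characteristic zero.
Then a subbundle of rank $r$ has degree at most $r(n-r)g_+$.
\end{lem}
\begin{proof}
Let $\mu_1\geq\dots\geq\mu_n$ be the Harder--Narasimhan slopes of $D$, with multiplicity.
Their sum is zero.
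Suppose that $\mu_i-\mu_{i+1}>2g_+$, and let $D'$ be the step of rank $i$ of the filtration.
Then $\operatorname{Hom}(D',(D/D')\otimes\Omega^1)=0$, so $D'$ is horizontal and has degree zero.
This is impossible, because a nontrivial Harder--Narasimhan step of a bundle of degree zero has positive degree.
So all the gaps are at most $2g_+$.
A subbundle of rank $r$ therefore has degree at most
\[
\mu_1+\dots+\mu_r=\frac1n\sum_{i\leq r<j}(\mu_i-\mu_j)\leq\frac{2g_+}{n}\sum_{i\leq r<j}(j-i)=r(n-r)g_+ .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

(i) After restricting to a smooth curve section of $X_{\overline K}$, we have $\deg\LL=\sum_{j\geq1}\deg\Fil^jD$.
If $\Fil^jD=\Fil^{j-1}D$, then $\Fil^jD$ is horizontal by Griffiths transversality, and has degree zero.
The other subbundles $\Fil^jD$ have pairwise distinct ranks.
By Lemma \ref{lem:HN},
\[
\deg\LL\leq g_+\sum_{r=1}^{n-1}r(n-r)=\frac{n^3-n}{6}\,g_+ .
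\]

(ii) Apply Proposition \ref{prop:formula} to the identity of $X_k$, and use Lemmas \ref{lem:nef} and \ref{lem:length} (ii).

(iii) Apply Proposition \ref{prop:formula} to a general curve section $C$ of $X_k$.
By Proposition \ref{prop:positive}, we have $\sum_ye_y\geq\sum_\eta\ell_\eta\,(C\cdot\overline{\{\eta\}})$.

(iv) Suppose that $Z$ contains a closed point $x$.
Let $Y$ be the intersection of $X_k$ with $d-1$ general hyperplanes through $x$.
These hyperplanes have no other base point, and $\dim Z\leq d-1$.
So $Y$ is a curve, it is smooth at $x$, and it meets $Z$ in a finite set.
By Proposition \ref{prop:formula}, $\lambda$ has nonnegative degree on the normalization of each reduced component of $Y$.

The defect of the branch of $Y$ at $x$ is positive by Proposition \ref{prop:positive}, and it is an integer by Lemma \ref{lem:length} (iii).
So $\lambda$ has degree at least $p-1$ on the component through $x$.
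By \eqref{eq:degree}, $\deg\LL=\lambda\cdot Y\geq p-1$.\qed

\begin{cor}\label{cor:wach}
Let $k$ be finite, let $K=F$, and assume \eqref{eq:bound}.
A $\ZZ_p$-local system $\LL$ of rank $n$ on $X_F$ is crystalline if and only if $\fX$ is covered by charts on which $\LL$ has finite $q$-height in the sense of \cite{Abh1}.
In this case its Wach module is projective on every chart.
\end{cor}
\begin{proof}
Finite $q$-height implies crystalline, by the main theorem of \cite{Abh1}.
Conversely, let $\LL$ be crystalline, and twist it as in \S\ref{sec:crystals}.
By Theorem \ref{thm:main} and \S\ref{subsec:wach}, $\bN(T)$ is projective on every chart, hence free on sufficiently small ones.
The only requirement of \cite[Definition 1.3]{Abh1} not yet checked is the inclusion $\bN(T)\subset\bA^+\otimes T$, where $\bA^+\subset\bA$ are the period rings of that paper.
Let $Y$ be the matrix over $\bA$ expressing a basis of $\bN(T)$ in a basis of $T$.
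Then $\varphi(Y)=Y\Phi$ for a matrix $\Phi$ over $\bA_R^+$.
By the lemmas on matrices in \cite[\S3.1]{Abh1}, any solution of such an equation has entries in $\bA^+$.
\end{proof}

\subsection{$p$-divisible groups and abelian schemes}

\begin{cor}\label{cor:bt}
Let $\LL$ be crystalline of rank $n$, with Hodge--Tate weights in $\{0,1\}$.
If $\deg\LL<p-1$, then $\LL$ is the Tate module of a $p$-divisible group over $X$.
This applies whenever $p>1+n^2g_+/4$.
\end{cor}
\begin{proof}
The crystal $\cE=\cE(\LL^\vee)$ satisfies $E\cE\subset\varphi^*\cE\subset\cE$.
Indeed, by reflexivity this can be checked after inverting $p$ and completing along $E$, where it is the assumption on the weights.
Since $\deg\LL^\vee=\deg\LL$, Theorem \ref{thm:main} shows that $\cE$ is a vector bundle.
By flat descent from the charts, the analytic $F$-crystal of $\LL^\vee$ then extends to an $F$-crystal in vector bundles on the absolute site, of height at most one.

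On a smooth formal $O_K$-scheme, these $F$-crystals are exactly the prismatic Dieudonn\'e crystals of $p$-divisible groups, and the \'etale realization is the dual of the Tate module (see \cite{ALB,DLMS}).
The resulting group over $\fX$ is algebraic, because $X$ is proper.
Finally, Lemma \ref{lem:HN} gives $\deg\LL\leq n^2g_+/4$.
\end{proof}

The passage from $p$-divisible groups to abelian schemes follows the method of \cite[Chapter V, \S6]{FC}.

\begin{cor}\label{cor:ab}
Let $\mathcal A_K$ be an abelian scheme of relative dimension $a$ over $X_K$, with good reduction at the generic point of $X_k$.
If $p>1+ag_+$, then $\mathcal A_K$ extends to an abelian scheme over $X$.
\end{cor}
\begin{proof}
Let $\ell\neq p$ be an odd prime.
By Zariski--Nagata purity, $T_\ell\mathcal A_K$ extends to a local system on $X$.
By the criterion of N\'eron--Ogg--Shafarevich, $\mathcal A_K$ then has good reduction along every trait in $X$ whose generic point lies in $X_K$.
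In particular, $\LL=T_p\mathcal A_K$ is crystalline at all closed points of $X_K$, and so it is crystalline by \cite[Theorem 1.1]{GY}.
The number $\deg\LL$ is the degree of the Hodge bundle on a curve section.
By the Arakelov inequality \cite{Fal,Del}, it is at most $ag_+$.
So by Corollary \ref{cor:bt}, $\mathcal A_K[p^\infty]$ extends to a $p$-divisible group $G$ over $X$.

Choose a polarization of $\mathcal A_K$.
By Tate's theorem \cite{Tat}, it induces a map $G\to G^\vee$.
Let $X'\to X$ be a finite \'etale Galois cover trivializing $\mathcal A_K[\ell]$.
We obtain a map from $X'_K$ to the moduli scheme $\mathcal S$ over $O_K$ of polarized abelian varieties with level $\ell$ structure.
Let $Y$ be the normalization of the closure of its graph in $X'\times\mathcal S$.
The good reduction along traits shows that the birational map $Y\to X'$ is proper.
By Tate's theorem on $Y$, the polarized $p$-divisible group pulled back from $\mathcal S$ is the pullback of $G$.

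Let $y$ be a geometric closed point of $Y_k$, with image $x$ in $X'$.
By the Serre--Tate theorem, $G$ defines a map $\Spf\widehat\cO_{X',x}\to\mathcal S$, through which the given map $\Spf\widehat\cO_{Y,y}\to\mathcal S$ factors.
As $Y$ is finite over $X'\times\mathcal S$, the point $y$ is isolated in its fibre over $X'$.
Hence $Y=X'$ by Zariski's main theorem, and $\mathcal A_K$ extends over $X'$.
The extension is unique and polarized, so it descends to $X$.
\end{proof}

\section{A non-projective Wach module on a projective curve}\label{sec:example}

We end by showing that Theorem \ref{thm:intro} needs a hypothesis on $p$, even when $K$ is unramified.

Take $K=F$ and $E=u-p$.
Let $X/W$ be a component of a Shimura curve attached to an indefinite quaternion division algebra over $\QQ$ which is split at $p$, with sufficiently small level prime to $p$.
It is smooth and projective.
It carries a $p$-divisible group of height $2$ and dimension $1$, which is ordinary on $X_k$ outside a finite nonempty set of supersingular points.
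Let $\LL$ be the dual of its Tate module.
Then $\cE(\LL)$ is a vector bundle, on which the determinant of Frobenius is $E$ times a unit.

Put $\LL''=\LL(1-p)\oplus\Sym^{p^2}\LL$.
The character $\FF_p(1-p)$ is trivial, and $w\mapsto w^{p^2}$ is an $\FF_p$-linear map from $\LL/p$ to $\Sym^{p^2}(\LL/p)$.
So we have a sub-local system
\[
\Delta=\{(w,w^{p^2}):w\in\LL/p\}\subset\LL''/p .
\]
Let $\LL'\subset\LL''$ be its preimage.
It is a crystalline $\ZZ_p$-local system of rank $p^2+3$.

\begin{prop}
Every supersingular point of $X_k$ lies in $Z(\LL')$.
\end{prop}
\begin{proof}
Work on a chart, localized at a supersingular point $x$.
Let $\fM$, $\fM'$ and $\fM''$ be the $A_x$-modules of $\LL$, $\LL'$ and $\LL''$.
The first and the last are free, and $p\fM''\subset\fM'\subset\fM''$.
Let $\Omega$ be a separable closure of $\Frac(A_x/p)$.
The stalk of $\LL/p$ is $(\fM\otimes\Omega)^{\varphi=1}$, and likewise for $\LL'$ and $\LL''$.
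In particular, the image of $\fM'\otimes\Omega$ in $\fM''\otimes\Omega$ is $\Delta\otimes\Omega$.

Suppose that $\fM'$ is free.
Then $\fM''/\fM'$ has projective dimension one over $A_x$.
By the Auslander--Buchsbaum formula, it is free over the regular local ring $A_x/p$.
So $\Delta\otimes\Omega$ comes from a direct summand of $\fM''/p$, and its Pl\"ucker coordinates generate a principal fractional ideal of $A_x/p$.
We now compute them.

Choose a basis $e_1,e_2$ of $\fM$, and let $\Phi$ be the matrix of $\varphi^2$ modulo $p$.
Its determinant is a unit times $u^{p+1}$.
If $w=a_1e_1+a_2e_2$ is fixed by $\varphi$, then
\[
\begin{pmatrix}a_1\\a_2\end{pmatrix}=\Phi\begin{pmatrix}a_1^{p^2}\\a_2^{p^2}\end{pmatrix},
\qquad
w^{p^2}=a_1^{p^2}e_1^{p^2}+a_2^{p^2}e_2^{p^2}.
\]
The module of $\ZZ_p(1-p)$ has a basis $\epsilon$ with $\varphi(\epsilon)\equiv(cu)^{p-1}\epsilon$ modulo $p$, for some unit $c$.
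The vector $(cu)^{-1}\epsilon$ is then fixed by $\varphi$.
So in the bases $e_i^{p^2}$ and $e_i\otimes\epsilon$, the plane $\Delta\otimes\Omega$ is the graph of a unit multiple of $u^{-1}\Phi$.
Up to units, its nonzero Pl\"ucker coordinates are among $1$, the entries of $u^{-1}\Phi$, and $u^{p-1}$.
After multiplication by $u$, they generate the ideal
\[
J=(u,\Phi_{11},\Phi_{12},\Phi_{21},\Phi_{22})\subset A_x/p .
\]

On a Dieudonn\'e module of height $2$ and dimension $1$, the square of Frobenius vanishes modulo $p$ exactly in the supersingular case.
So $\Phi$ modulo $u$ vanishes at $x$, but not at the generic point of $X_k$.
Thus $J$ is a proper ideal of height two, and it is not principal.
This contradiction shows that $\fM'$ is not free.
\end{proof}

A single Shimura curve serves for all but finitely many $p$.
So, for its genus, any bound which could replace \eqref{eq:bound} must be at least $\sqrt{n-3}$ for infinitely many $n$.

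\end{document}
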